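\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,graphicx,url}
\usepackage[vlined,linesnumbered,ruled]{algorithm2e}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\def\myparagraph#1{\vspace{2pt}\noindent\textbf{#1}\enspace\ignorespaces}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calR}{\mathcal R}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\mathrm{wt}}

\title{\Large\bf Approximate Multicommodity Flow in Planar and\\ Minor-Free Graphs in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized $(1-\eps)$-approximation algorithm for maximum and concurrent multicommodity flow in undirected planar graphs that takes $\Ot((m+k)\,\mathrm{poly}(1/\eps))$ time, where $m$ is the number of edges and $k$ the number of commodities. The result extends to $K_h$-minor-free graphs at a cost polynomial in $h$. For fixed $h$ and $\eps$, the flow values can be computed in polylogarithmic depth. The running times of known approximation schemes grow like $m\min\{k,n\}$ on $n$-vertex graphs, which is quadratic when there are many commodities.

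The algorithm rests on a structural theorem. Suppose that we add to a $K_h$-minor-free graph a congestion-approximating tree with very small capacities. Then any multicommodity flow can be regrouped into single-source flows, only $\Ot(h^2\eps^{-2})$ of which meet any given vertex. This yields a linear program of nearly linear size that describes the achievable throughputs up to a factor $1+\eps$. Combined with Kolmogorov's multiplicative-weights theorem for mixed block constraints, it also reduces the problem to $\Ot(h^2\eps^{-4})$ single-commodity minimum-cost flows, however large $k$ is.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a connected undirected graph with $n$ vertices, $m$ edges and capacities $u_e>0$. Let $(s_i,t_i)$, $i\in[k]$, be pairs of distinct vertices. We study the polytope
\begin{equation}\label{eq:B}
 \calB=\Bigl\{\beta\in\mathbb R^k_{\ge0}\;:\;\text{there are $s_i$-$t_i$ flows $f_i$ of values $\beta_i$ with }\sum_i|f_i(e)|\le u_e\ \ \forall e\in E\Bigr\}.
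\end{equation}
Given rewards $\gamma_i>0$, the \emph{maximum multicommodity flow} problem (M-MCF) is to maximize $\gamma^\top\beta$ over $\calB$. Given demands $d_i>0$, the \emph{concurrent multicommodity flow} problem (C-MCF) is to find the largest $\lambda$ with $\lambda d\in\calB$. Capacities, rewards and demands are integers. These integers, $k$ and $1/\eps$ are bounded by a polynomial in $n$. The notation $\Ot$ hides powers of $\log n$, and running times count arithmetic operations.

Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that $G$ has no $K_h$ minor. For both M-MCF and C-MCF, there is a randomized algorithm that with high probability returns a vector $\beta\in\calB$ of objective value at least $(1-\eps)\OPT$ in time
\[
 \Ot\bigl((m+k)\,h^6\eps^{-8}\bigr).
\]
It can be run in parallel with the same work and with depth $(h\eps^{-1}\log n)^{O(1)}$.
\end{theorem}

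Planar graphs have $h=5$, and graphs of bounded genus or bounded treewidth have $h=O(1)$. The algorithm needs neither an embedding nor the value of $h$. The flows themselves are also available, in the form described in Section~\ref{sec:output}.

\subsection{Removing the factor $k$}
Block multiplicative-weights (MWU) algorithms treat each commodity as a block and solve one minimum-cost flow problem per step. Kolmogorov~\cite{Kolmogorov2026} recently extended their analysis to mixed packing and covering constraints. He thereby solved M-MCF with $\Ot(k\eps^{-2})$ min-cost-flow calls, which takes $\Ot(km\eps^{-2})$ time in planar graphs. Chen, Graur and Sidford~\cite{CGS2025} achieve $km^{1+o(1)}\eps^{-1}$ in all graphs, and they name the regime of large $k$ as a direction for future work. Since single-commodity flows now cost almost nothing beyond reading the graph~\cite{CKLPPS2025,Wice2026}, the factor $k$ is the only polynomial overhead left for fixed $\eps$. We show that in undirected minor-free graphs it can be dropped from the reduction.

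\begin{theorem}\label{thm:mincost}
The approximation guarantee of Theorem~\ref{thm:main} can also be achieved with $\Ot(h^2\eps^{-4})$ exact minimum-cost-flow calls and $\Ot((m+k)h^2\eps^{-4})$ additional time. Each call is made on a directed graph with $\Ot(m+k)$ arcs and polynomially bounded integer data.
\end{theorem}

With the solver of~\cite{CKLPPS2025} the total time is $(m+k)^{1+o(1)}h^2\eps^{-4}$. With the solver in the recent preprint~\cite{Wice2026} it is $\Ot((m+k)h^2\eps^{-4})$ in expectation. Theorem~\ref{thm:main} depends on neither. Every graph is $K_h$-minor-free for some $h=O(\sqrt m)$. For $k=O(m)$ and fixed $\eps$, a smaller exponent of $h$ would therefore improve the classical $\Ot(m^2)$ bound for all sparse undirected graphs.

The usual linear program for $\calB$ has $km$ variables. The reason behind both theorems is that a much smaller one is nearly as accurate.

\begin{theorem}\label{thm:lp}
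Suppose that $G$ has no $K_h$ minor. In time $\Ot((m+k)h^2\eps^{-2})$ one can write down a system of linear inequalities whose projection $\mathcal P$ onto the variables $\beta$ satisfies, with high probability,
\[
 \calB\subseteq\mathcal P\subseteq(1+\eps)\calB .
\]
\end{theorem}

The idea is as follows. Commodities whose paths all visit one common vertex, a \emph{hub}, can share a single flow, because the units leaving the hub are interchangeable. A vertex of $G$ usually has far too little capacity to be a hub. We therefore attach to $G$ a R\"acke tree and take its nodes as hubs. The tree capacities are scaled down so much that any traffic on the tree fits into an $\eps$ fraction of the capacities of $G$.

Two facts make this work. First, a flow path can make a random detour to a hub that uses each tree edge only rarely, provided that the hubs hit every short chain of clusters (Lemma~\ref{lem:detour}). Second, in a minor-free graph such hubs can be chosen so that each vertex deals with only a few of them (Theorem~\ref{thm:cover}).

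Our results are confined to undirected graphs and are randomized, whereas the reduction in~\cite{Kolmogorov2026} is deterministic and allows directed graphs. Our dependence on $\eps$ is also worse, so the earlier algorithms remain faster when $k$ is small compared with $h$ and $1/\eps$.

\subsection{Other related work}

\myparagraph{Multicommodity-flow algorithms}
Table~\ref{tab:history} lists the main bounds. Shortest-path MWU methods~\cite{GargKonemann1998,Fleischer2000,Karakostas2008,Madry2010} avoid a factor $k$, partly by grouping commodities with a common source, but they pay a factor $n$ or $m$ instead. Running times close to $m+k$ are known in general undirected graphs with a polylogarithmic~\cite{RST2014,Peng2016} or large constant~\cite{HHLRS2024} approximation factor. The parallel approximation scheme of~\cite{HJLSW2025} has depth $m^{o(1)}$ and work $km^{1+o(1)}$ for fixed $\eps$.

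For undirected planar graphs, Filtser et al.~\cite{FGPP2024} maintain $(1+\eps)$-approximate distances with $n^{o(1)}$ update time when $\eps\ge1/\mathrm{polylog}\,n$. Inserting such a structure into a shortest-path MWU method is a natural route to almost linear time in that class. That route is sequential, carries an $n^{o(1)}$ overhead and relies on planarity. We use no dynamic distance oracle.

\begin{table}[t]
\centering\small
\resizebox{\textwidth}{!}{%
\begin{tabular}{@{}lclll@{}}
\hline
work & problem & factor & time & graphs\\
\hline
Fleischer~\cite{Fleischer2000} & M & $1+\eps$ & $\Ot(m^2\eps^{-2})$ & directed\\
Madry~\cite{Madry2010} & CM & $1+\eps$ & $\Ot((m+k)n\eps^{-2})$ & directed\\
Sherman~\cite{Sherman2017} & C & $1+\eps$ & $\Ot(km\eps^{-1})$ & undirected\\
Chen-Graur-Sidford~\cite{CGS2025} & CM & $1+\eps$ & $km^{1+o(1)}\eps^{-1}$ & directed\\
Kolmogorov~\cite{Kolmogorov2026} & M & $1+\eps$ & $\Ot(km\eps^{-2})$ & directed, small separators\\
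\hline
R\"acke-Shah-T\"aubig, Peng~\cite{RST2014,Peng2016} & C & $O(\log^4n)$ & $\Ot(m+k)$ & undirected\\
Haeupler et al.~\cite{HHLRS2024} & CM & $O_c(1)$ & $O((m+k)^{1+c})$ & undirected\\
\hline
{\bf Theorem~\ref{thm:main}} & CM & $1+\eps$ & $\Ot((m+k)h^6\eps^{-8})$ & undirected, $K_h$-minor-free\\
{\bf Theorem~\ref{thm:mincost}} & CM & $1+\eps$ & $\Ot(h^2\eps^{-4}T_{\rm mincost})$ & undirected, $K_h$-minor-free\\
\hline
\end{tabular}}
\caption{Approximation algorithms for C-MCF (C) and M-MCF (M). Here $c>0$ is any constant, and $T_{\rm mincost}$ is the time of one minimum-cost flow computation on $\Ot(m+k)$ arcs.}
\label{tab:history}
\end{table}

\myparagraph{Congestion approximators}
The trees we use go back to R\"acke~\cite{Racke2002}. Sherman~\cite{Sherman2013} and Kelner et al.~\cite{KLOS2014} introduced the practice of leaving a small residual demand, certified by such a structure, and removing it later. Adding low-capacity shortcuts that can be routed back into the graph is central to~\cite{BBLST2025,HJLSW2025}. Those shortcuts reduce the number of hops; ours reduce the number of commodities.

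\myparagraph{Hubs in minor-free graphs}
Distance oracles send paths through a few portals on separators~\cite{Thorup2004,AbrahamGavoille2006}, and a nearly linear construction for minor-free graphs appeared very recently~\cite{SPD2026}. Portals ignore capacities. Our covers are closer to those obtained from weak coloring numbers~\cite{HeuvelEtAl2017}, but we need them in a graph of overlapping clusters, which is not minor-free. To construct them we adapt the argument that a low-congestion flow yields a clique minor~\cite{BLR2010,KorhonenLokshtanov2024}. As in~\cite{BKLLM2026}, that flow is built from repeated breadth-first searches.

\subsection{Representation of the output}\label{sec:output}
Listing all $k$ flows may take $\Omega(kn)$ space even when $G$ is a path, so a nearly linear algorithm must represent them implicitly.

\begin{theorem}\label{thm:flows}
Within the sequential bounds of Theorem~\ref{thm:main}, or of Theorem~\ref{thm:mincost}, one can also build a data structure that fixes flows $f_1,\ldots,f_k$ witnessing $\beta\in\calB$ as in~\eqref{eq:B}. Given $i$, it outputs the vector $f_i\in\mathbb R^E$ in time $\Ot(mh^2\eps^{-2})$.
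\end{theorem}

\section{Algorithm and guarantees}

A flow is a signed vector on arbitrarily oriented edges. A \emph{demand vector} is a vector $b\in\mathbb R^V$ with $b(V)=0$, where $b(Y)=\sum_{v\in Y}b(v)$. A flow \emph{routes} $b$ if its net inflow at each vertex $v$ is $b(v)$. The \emph{congestion} of a family of flows $(f_i)$ is $\max_e\sum_i|f_i(e)|/u_e$. We write $\partial Y$ for the set of edges with exactly one end in $Y$.

\myparagraph{Clusters}
For a family $\calC$ of vertex sets and a family of demand vectors $(b_i)$, put
\[
 \|(b_i)\|=\max_{Y\in\calC\setminus\{V\}}\ \frac{\sum_i|b_i(Y)|}{u(\partial Y)} .
\]

\begin{theorem}[\cite{RST2014,Peng2016}; in parallel, \cite{AKLPWWZ2024}]\label{thm:tree}
With $\Ot(m)$ work and polylogarithmic depth one can compute a laminar family $\calC$ of \emph{clusters}, including $V$ and all singletons, for which the following holds with high probability. There are $D,\alpha=\log^{O(1)}n$ such that each vertex lies in at most $D$ clusters, and every family $(b_i)$ can be routed in $G$ with congestion at most $\alpha\|(b_i)\|$.
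\end{theorem}

Let $T$ be the tree of inclusions on $\calC$. Theorem~\ref{thm:tree} is usually stated for demands between pairs. The form above follows by routing each $b_i$ in $T$ and decomposing it into leaf-to-leaf paths.

We may assume that \emph{every cluster induces a connected subgraph}. To arrange this, replace each cluster $Y$ by the components $Y'$ of $G[Y]$. The family stays laminar and $D$ does not grow. The quantity $\|(b_i)\|$ does not decrease, because $\sum_{Y'}u(\partial Y')=u(\partial Y)$.

Let $G^+$ be the union of $G$ and $T$, with the leaf $\{v\}$ identified with the vertex $v$. For a flow $g$ in $G^+$, we denote by $g(Y)$ its value on the tree edge joining $Y$ to its parent.

\myparagraph{Covers}
Let $H$ be the graph on $\calC$ in which distinct clusters $Y,Y'$ are adjacent if some edge $vw\in E$ has $v\in Y$ and $w\in Y'$. It has fewer than $2n$ nodes and $O(mD^2)$ edges. If a set of clusters is connected in $H$, then its union is connected in $G$.

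A \emph{region} is a pair $(X_j,R_j)$ with $X_j\in\calC$ and $X_j\subseteq R_j\subseteq V$. We call $X_j$ its \emph{hub}. For an integer $q\ge2$, a family of regions is a \emph{$q$-cover} if it has the following property.
\begin{center}
\setlength{\fboxsep}{8pt}
\fbox{\begin{minipage}{0.88\textwidth}
For every set $\calY$ of at most $q$ clusters that is connected in $H$, there is a region $j$ with $X_j\in\calY$ and $\bigcup\calY\subseteq R_j$.
\end{minipage}}
\end{center}

To build a cover we use exponential-shift clustering~\cite{MPX2013,MPVX2015}. Given an unweighted graph with at most $2n$ nodes and a parameter $\xi\in(0,1/2]$, it produces a random partition in nearly linear work and $\Ot(1/\xi)$ depth. With high probability each part lies in a ball of radius $\Delta=O(\xi^{-1}\log n)$. Any fixed ball of radius $q$ meets more than one part with probability at most $2q\xi$. We take
\[
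 L=\lceil\log_{10/9}(2n)\rceil+1,\qquad \xi=\frac1{4qL},\qquad\text{so that}\quad\Delta=O(q\log^2n).
\]

\begin{algorithm}[H]
\DontPrintSemicolon
set $S=\varnothing$ and $\wt(Y)=0$ for all $Y\in U$\;
\While{a fresh uniform sample of $\Theta(\log n)$ nodes of $U$ contains a node of $U\setminus S$ whose ball of radius $2\Delta$ in $H[U\setminus S]$ has more than $0.9|U|$ nodes}{
 take a breadth-first search tree of that ball, rooted at its center\;
 for each node $Y$ of the tree, add $(\text{size of the subtree of }Y)/|U|$ to $\wt(Y)$\;
 set $S=\{Y\in U:\wt(Y)\ge1\}$\;
}
output the region $(X,\bigcup U)$ for each $X\in S$\;
partition $H[U\setminus S]$ by exponential-shift clustering, and call ${\tt Cover}$ on each part\;
\caption{${\tt Cover}(U)$, for a nonempty set $U\subseteq\calC$.}
\label{alg:cover}
\end{algorithm}

\begin{theorem}\label{thm:cover}
Suppose that $G$ has no $K_h$ minor. With high probability, the regions output by $\Theta(\log n)$ independent runs of ${\tt Cover}(\calC)$ form a $q$-cover. They can be divided into $M=\Ot(h^2q^2)$ groups so that each vertex lies in at most $D$ of the sets $R_j$ of any one group. The computation takes $\Ot(mh^2q^2)$ work and $\Ot(h^2q^2)$ depth.
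\end{theorem}

In particular, each vertex lies in at most $\kappa:=MD$ regions.

\myparagraph{Hub flows}
Let $E_j$ be the edge set of $G[R_j]$, and let $I_j=\{i:s_i,t_i\in R_j\}$. A \emph{hub flow} consists of numbers $\beta_{ij}\ge0$ for $i\in I_j$, and of one flow $g_j$ in $G^+$ for each region $j$. The flow $g_j$ has the node $X_j$ as its only source, and it delivers to each vertex $v$ the amount
\[
 B_j(v)=\sum_{i\in I_j:\,s_i=v}\beta_{ij}+\sum_{i\in I_j:\,t_i=v}\beta_{ij}.
\]
The \emph{value} of the hub flow is the vector $\beta$ with $\beta_i=\sum_j\beta_{ij}$. We say that it has \emph{load} $(\lambda,\delta)$ if
\[
 \sum_j|g_j(e)|\le\lambda u_e\quad\forall e\in E,\qquad\quad
 \sum_j|g_j(Y)|\le\delta\,u(\partial Y)\quad\forall Y\in\calC\setminus\{V\}.
\]
It is \emph{local} if each $g_j$ uses only $E_j$ and the tree edges below $X_j$, and satisfies $|g_j(Y)|\le2u(\partial Y\cap E_j)$ for all $Y$.

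\begin{theorem}\label{thm:hub}
Suppose that the regions form a $q$-cover.
\begin{itemize}
\item[(a)] Every $\beta\in\calB$ is the value of a local hub flow of load $(1,2/q)$.
\item[(b)] If $\beta$ is the value of a hub flow of load $(\lambda,\delta)$, then $\beta/(\lambda+\alpha\delta)\in\calB$.
\end{itemize}
\end{theorem}

The full algorithm computes $\calC$, builds a $q$-cover for $q=\lceil2\alpha/\eps\rceil$, and then optimizes over hub flows. The last step is described in Section~\ref{sec:mcf}.

\section{Proofs of Theorems~\ref{thm:cover} and~\ref{thm:hub}}

\subsection{Analysis of Algorithm~\ref{alg:cover}}

\myparagraph{Bounding the number of hubs}
The next lemma is the only place where the excluded minor is used.

\begin{lemma}\label{lem:minor}
In every call, the loop is executed $O(h^2\Delta D\log h)$ times, and at its end $|S|=O(h^2\Delta^2D\log h)$.
\end{lemma}

\begin{proof}
Suppose that $J$ iterations have been executed, producing trees $\Gamma_1,\ldots,\Gamma_J$. A node gains weight at most $1$ per iteration, and it gains none after entering $S$. Hence $\wt(Y)\le2$ for all $Y$. Each tree has depth at most $2\Delta$, so it adds at most $2\Delta+1$ to the total weight. Thus $|S|\le J(2\Delta+1)$, and it remains to bound $J$.

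By the Kostochka-Thomason theorem~\cite{Kostochka1984,Thomason1984}, there is an integer $p=O(h\sqrt{\log h})$ such that every graph with at most $p$ vertices and at least $\frac15\binom p2$ edges has a $K_h$ minor. We derive a contradiction from
\begin{equation}\label{eq:J}
 J\ge180\,p^2(4\Delta+1)D .
\end{equation}

Let $Q$ be obtained from $K_p$ by replacing each edge with a path of three edges, which we call a \emph{link}. Make the following choices uniformly and independently: a node $\omega_a\in U$ for each vertex $a$ of $Q$, and one of the $J$ trees for each edge $e=ab$ of $Q$. If the tree chosen for $e$ contains both $\omega_a$ and $\omega_b$, let $P_e$ be the set of nodes on their two paths to the root. Otherwise let $P_e=\varnothing$. Each tree contains more than $0.9|U|$ nodes, so $\Pr[P_e=\varnothing]\le0.2$. If $P_e\ne\varnothing$, then $V_e:=\bigcup P_e$ is connected in $G$ and contains $\omega_a\cup\omega_b$.

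A cluster $Y$ lies on the root path of $\omega_a$ exactly when $\omega_a$ is in the subtree of $Y$. Therefore
\[
 \Pr[Y\in P_e]\le\frac{2\,\wt(Y)}J\le\frac4J\qquad\text{for every }Y\in\calC,
\]
where clusters outside $U$ have weight $0$. Now let $e,e'$ be edges of $Q$ with no common end, so that $P_e$ and $P_{e'}$ are independent. By laminarity, $V_e$ meets $V_{e'}$ only if a member of one of $P_e,P_{e'}$ contains a member of the other. Since $|P_e|\le4\Delta+1$, at most $(4\Delta+1)D$ clusters contain a member of $P_e$. The same is true of $P_{e'}$. It follows that
\[
 \Pr[V_e\cap V_{e'}\ne\varnothing]\le\frac{8(4\Delta+1)D}J .
\]

Call a link \emph{good} if, for each of its three edges $e$, the set $V_e$ is nonempty and is disjoint from $V_{e'}$ whenever $e'$ has no common end with $e$. The graph $Q$ has $3\binom p2$ edges. By~\eqref{eq:J}, a link fails to be good with probability at most
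\[
 3\cdot0.2+3\cdot3\binom p2\cdot\frac{8(4\Delta+1)D}J\le0.8 .
\]
Fix an outcome with at least $\frac15\binom p2$ good links.

For a vertex $a$ of $K_p$ that is an end of some good link, let $A_a$ be the union of the sets $V_e$ over the edges $e$ at $a$ that belong to good links. Each of these sets contains $\omega_a$, so $A_a$ is connected. Edges of $Q$ at different vertices of $K_p$ have no common end, so the sets $A_a$ are pairwise disjoint. If $e$ is the middle edge of a good link between $a$ and $b$, then $V_e$ meets $A_a$ and $A_b$. It avoids all other sets $A_c$, and it avoids the sets of all other middle edges. It thus contains a path from $A_a$ to $A_b$ whose interior is disjoint from all sets $A_c$ and from all other such paths. Consequently $G$ has a minor with at most $p$ vertices and at least $\frac15\binom p2$ edges, and hence a $K_h$ minor.
\end{proof}

\myparagraph{Proof of Theorem~\ref{thm:cover}}
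Suppose that $H[U\setminus S]$ has a ball of radius $\Delta$ with more than $0.9|U|$ nodes. Every node of this ball passes the test of the loop, and with high probability one of them is sampled. So with high probability there is no such ball when the loop ends, and every part has at most $0.9|U|$ nodes. Each run then has at most $L$ levels of recursion.

Fix a cluster $Y_0$ and a run. Consider a call with $Y_0\in U\setminus S$. Conditioned on everything before its partitioning step, the ball of radius $q$ around $Y_0$ in $H[U\setminus S]$ is split with probability at most $2q\xi=1/(2L)$. With probability at least $1/2$ this happens at none of the first $L$ levels, in which case we call the run \emph{safe} for $Y_0$. With high probability every cluster has a safe run.

Let $\calY$ be a connected set of at most $q$ clusters. Pick $Y_0\in\calY$ and follow a run that is safe for $Y_0$. Initially $\calY\subseteq U$. If $\calY\subseteq U$ and $\calY$ meets $S$, then the call outputs a region with hub in $\calY$ that contains $\bigcup\calY$, as required. If $\calY\subseteq U\setminus S$, then $\calY$ lies in the ball of radius $q$ around $Y_0$, so it is passed whole to one recursive call. The recursion ends, so the first case eventually occurs.

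Number the elements of $S$ in each call. Put two regions in the same group if they come from the same run and the same level and their hubs have the same number. By Lemma~\ref{lem:minor} there are $\Ot(h^2q^2)$ groups. The sets $U$ on one level are disjoint and a vertex lies in at most $D$ clusters, so it lies in at most $D$ regions of a group.

Finally, each call performs $\Ot(h^2q)$ searches of depth $2\Delta=\Ot(q)$ in $H[U]$, and the graphs $H[U]$ on one level have $\Ot(m)$ edges in total. Listing the regions takes $\Ot(\kappa n)$ work. This gives the stated work and depth. \qed

\subsection{From flows to hub flows: proof of Theorem~\ref{thm:hub}(a)}

Let $\pi$ be a simple path in $G$. For $Y\in\calC\setminus\{V\}$, let $N_Y(\pi)$ be the number of edges of $\pi$ in $\partial Y$. A \emph{detour} for $\pi$ is a pair $(j,v)$ such that $\pi$ lies in $G[R_j]$ and $v$ is a vertex of $\pi$ in $X_j$. It stands for the path in $T$ between $X_j$ and the leaf $v$. Accordingly, we say that it \emph{uses} the clusters $Y$ with $v\in Y\subsetneq X_j$.

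\begin{lemma}\label{lem:detour}
For every simple path $\pi$ there is a probability distribution over its detours such that
\[
 \Pr[\text{the detour uses }Y]\le N_Y(\pi)/q\qquad\forall\,Y\in\calC\setminus\{V\}.
\]
\end{lemma}

\begin{proof}
By linear programming duality it suffices to show the following. For all prices $c_Y\ge0$ there is a detour whose used clusters have total price at most
\[
 \theta:=\frac1q\sum_Yc_YN_Y(\pi).
\]
Give each edge $e$ the length $\sum_{Y:\,e\in\partial Y}c_Y$. Then $\pi$ has length $q\theta$. Walk along $\pi$ and divide its vertices greedily into maximal subpaths $\pi_1,\ldots,\pi_\ell$ of length at most $\theta$. Each subpath except the last, together with the edge that follows it, has length greater than $\theta$. Hence either $\ell=1$ or $(\ell-1)\theta<q\theta$. In both cases $\ell\le q$.

Let $Y_a$ be the smallest cluster containing $\pi_a$. Consecutive clusters $Y_a,Y_{a+1}$ are equal or adjacent in $H$. The cover therefore has a region $j$ with $X_j=Y_a$ for some $a$, and with $R_j\supseteq Y_1\cup\cdots\cup Y_\ell$. In particular $\pi$ lies in $G[R_j]$. Let $v$ be any vertex of $\pi_a$, and consider the detour $(j,v)$. A cluster $Y$ that it uses contains $v$ but, by minimality of $Y_a$, does not contain all of $\pi_a$. So $\pi_a$ has an edge in $\partial Y$. The total price of the used clusters is thus at most the length of $\pi_a$, which is at most $\theta$.
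\end{proof}

Now let $\beta\in\calB$. Decompose flows that witness this into simple paths $\pi$ with amounts $f_\pi$, discarding cycles. Distribute each amount $f_\pi$ among the detours of $\pi$ according to Lemma~\ref{lem:detour}. Suppose that an amount $\phi$ of an $s_i$-$t_i$ path $\pi$ is given to the detour $(j,v)$. We add $\phi$ to $\beta_{ij}$. In $g_j$ we send $2\phi$ units down the tree from $X_j$ to $v$, and from there $\phi$ units along $\pi$ to each of $s_i$ and $t_i$.

The result is a hub flow of value $\beta$. The load on the edges of $G$ has not increased. On the tree,
\[
 \sum_j|g_j(Y)|\le2\sum_\pi f_\pi\,\frac{N_Y(\pi)}q\le\frac2q\,u(\partial Y).
\]
A path contributes to $g_j(Y)$ only if it lies in $G[R_j]$ and has $N_Y(\pi)\ge1$. Such a path contains an edge of $\partial Y\cap E_j$. Hence $|g_j(Y)|\le2u(\partial Y\cap E_j)$, and the hub flow is local. \qed

\subsection{From hub flows to flows: proof of Theorem~\ref{thm:hub}(b)}\label{sec:back}

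Cancel cycles in each $g_j$, which does not increase the load, and direct its edges along the flow. For a vertex $v$ with $B_j(v)>0$, walk backwards from $v$, choosing each incoming edge with probability proportional to its flow. The walk ends at $X_j$. Let $g_{j,v}$ be the resulting unit flow from $X_j$ to $v$, that is, the expectation of the traversed path. All flows $g_{j,v}$ are directed like $g_j$, and induction in reverse topological order gives
\begin{equation}\label{eq:split}
 \sum_vB_j(v)\,g_{j,v}=g_j .
\end{equation}

The combination $\sum_j\beta_{ij}(g_{j,t_i}-g_{j,s_i})$ is an $s_i$-$t_i$ flow of value $\beta_i$ in $G^+$. Let $\hat f_i$ be its restriction to $E$, and let $r_i(v)$ be the net amount that it brings to $v$ through the tree. By conservation at the inner nodes of $T$, the vector $r_i$ is a demand vector, and $|r_i(Y)|$ is the absolute flow on the tree edge above $Y$. From~\eqref{eq:split} we conclude that
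\begin{equation}\label{eq:residual}
 \hat f_i\text{ routes }\beta_i(\one_{t_i}-\one_{s_i})-r_i,\qquad
 (\hat f_i)\text{ has congestion at most }\lambda,\qquad
 \|(r_i)\|\le\delta .
\end{equation}
By Theorem~\ref{thm:tree}, the residual demands $r_i$ can be routed with congestion $\alpha\delta$. Adding these flows to the $\hat f_i$ gives $s_i$-$t_i$ flows of values $\beta_i$ and congestion at most $\lambda+\alpha\delta$. \qed

\section{Maximum and concurrent multicommodity flow}\label{sec:mcf}

We now prove the theorems of the introduction. Fix a $q$-cover from Theorem~\ref{thm:cover} with $q=\lceil2\alpha/\eps\rceil$, so that $M,\kappa=\Ot(h^2\eps^{-2})$. The sets $E_j$ and $I_j$ can be listed with $\Ot(\kappa(m+k))$ work. We aim for the factor $1-O(\eps)$, which suffices after rescaling $\eps$.

A \emph{target} is a condition $\beta\ge d$ for a scaled demand vector $d$ in the case of C-MCF, and a condition $\gamma^\top\beta\ge F$ in the case of M-MCF. It is \emph{achievable} if some $\beta\in\calB$ satisfies it. A \emph{test} either fails or returns a hub flow of load $(1+O(\eps),O(1/q))$ whose value meets the target up to a factor $1-O(\eps)$. It is not allowed to fail on an achievable target.

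By Theorem~\ref{thm:hub}(b), a successful test gives a point of $\calB$ that meets the target up to a factor $1-O(\eps)$. The optimum lies between $n^{-O(1)}$ and $n^{O(1)}$. We start from an upper bound, halve the target until a test succeeds, and finish by binary search. This takes $O(\log n)$ tests, and every tested target is at least $\OPT/2$. It remains to implement a test.

\subsection{A small linear program: proofs of Theorems~\ref{thm:lp} and~\ref{thm:main}}

For a region $j$, introduce variables $\beta_{ij}\ge0$ for $i\in I_j$, and variables $x_{j,a}\ge0$ for both orientations $a$ of each edge of $E_j$. These describe the part of $g_j$ in $G$. Since $T$ is a tree, they also determine the rest of $g_j$, as follows.

For $Y\in\calC\setminus\{V\}$ let $W=V\setminus Y$ if $X_j\subseteq Y$, and let $W=Y$ otherwise. Thus $W$ is the set of leaves that the tree edge above $Y$ separates from the node $X_j$. The flow on that tree edge, in the direction away from $X_j$, must be
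\[
 z_{jY}=B_j(W)-\sum_{a\text{ enters }W}x_{j,a}+\sum_{a\text{ leaves }W}x_{j,a}.
\]
This linear form vanishes unless $Y$ meets $R_j$. For each $Y$ that does meet $R_j$, introduce a variable $y_{jY}\ge0$ and put $c_{jY}=u(\partial Y\cap E_j)$. Consider the system
\begin{subequations}\label{eq:lp}
\begin{align}
 \sum_j(x_{j,vw}+x_{j,wv})&\le u_{vw}&&\forall\,vw\in E,\label{eq:lp:a}\\
 \sum_jy_{jY}&\le\frac2q\,u(\partial Y)&&\forall\,Y\in\calC\setminus\{V\},\label{eq:lp:b}\\
 -y_{jY}\le z_{jY}&\le y_{jY}\le2c_{jY}&&\forall\,j,Y,\label{eq:lp:c}
\end{align}
\end{subequations}
and let $\beta_i=\sum_j\beta_{ij}$.

\myparagraph{Proof of Theorem~\ref{thm:lp}}
A local hub flow of load $(1,2/q)$ gives a solution of~\eqref{eq:lp}, with $y_{jY}=|g_j(Y)|$. Conversely, a solution gives a hub flow of load $(1,2/q)$. Since $2\alpha/q\le\eps$, Theorem~\ref{thm:hub} yields $\calB\subseteq\mathcal P\subseteq(1+\eps)\calB$.

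There are at most $2\kappa m$ variables $x_{j,a}$, and each occurs in at most $2D$ of the forms $z_{jY}$. There are at most $\kappa k$ variables $\beta_{ij}$, and each occurs in $z_{jY}$ only if $Y$ contains $s_i$, $t_i$ or $X_j$. There are at most $\kappa Dn$ variables $y_{jY}$. The system thus has $O(\kappa D(m+k))$ nonzero coefficients, and it can be written down with $\Ot(\kappa(m+k))$ work and polylogarithmic depth. \qed

\myparagraph{Proof of Theorem~\ref{thm:main}}
We use the following result of Young~\cite[Theorem~1]{Young2014}. Let $Px\le p$, $Cx\ge c$, $x\ge0$ be a feasible system with nonnegative data and $N$ nonzero coefficients. Then one can find $x\ge0$ with $Px\le(1+\eta)p$ and $Cx\ge c$ using $\Ot(N\eta^{-2})$ work and $\Ot(\eta^{-4})$ depth.

The target and the rows~\eqref{eq:lp:a},~\eqref{eq:lp:b} already have this form. To remove the negative coefficients from~\eqref{eq:lp:c}, introduce complementary variables $\bar x_{j,a},\bar y_{jY}\ge0$ and put
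\[
 \Lambda_{jY}=B_j(W)+\sum_{a\text{ enters }W}\bar x_{j,a}+\sum_{a\text{ leaves }W}x_{j,a}.
\]
Replace~\eqref{eq:lp:c} by the packing and covering rows
\begin{equation}\label{eq:positive}
 u_a\le x_{j,a}+\bar x_{j,a}\le u_a,\qquad
 y_{jY}+\bar y_{jY}\ge2c_{jY},\qquad
 \Lambda_{jY}+\bar y_{jY}\le3c_{jY},\qquad
 \Lambda_{jY}+y_{jY}\ge c_{jY}.
\end{equation}
Variables in a packing row with right-hand side $0$ are set to $0$. A solution of~\eqref{eq:lp} satisfies~\eqref{eq:positive} with $\bar x_{j,a}=u_a-x_{j,a}$ and $\bar y_{jY}=2c_{jY}-y_{jY}$, because then $\Lambda_{jY}=z_{jY}+c_{jY}$. So the new system is feasible if the target is achievable.

Run Young's algorithm with $\eta=1/(\kappa q)$. The test fails if no $\eta$-approximate solution is returned within the time bound. Otherwise, dropping the subscripts $jY$, the first pair of rows in~\eqref{eq:positive} gives $z+c\le\Lambda\le z+(1+\eta)c$. The other rows give
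\[
 z\le\Lambda-c\le(2+3\eta)c-\bar y\le y+3\eta c,\qquad\quad
 z\ge\Lambda-(1+\eta)c\ge-y-\eta c .
\]
An edge lies in at most $\kappa$ regions, so $\sum_jc_{jY}\le\kappa\,u(\partial Y)$. Hence
\[
 \sum_j|z_{jY}|\le\Bigl((1+\eta)\frac2q+3\eta\kappa\Bigr)u(\partial Y)\le\frac6q\,u(\partial Y).
\]
We have obtained a hub flow of load $(1+\eta,6/q)$ that meets the target. The work is $\Ot(\kappa(m+k)\cdot\kappa^2q^2)=\Ot((m+k)h^6\eps^{-8})$, and the depth is polynomial in $h$, $1/\eps$ and $\log n$. \qed

\subsection{Groups of regions as blocks: proof of Theorem~\ref{thm:mincost}}

We use~\cite[Theorem~1]{Kolmogorov2026} in the following form. Consider $M$ convex blocks coupled by $N$ linear constraints. Each constraint says that a sum of $M$ terms, one per block, is at most $1$, or that it is at least $1$. Suppose that every term takes values in $[0,\rho]$ on its block. Suppose also that an oracle minimizes, over a given block and to additive accuracy $\eps/M$, any convex combination of that block's terms, where terms of covering constraints are negated. Then $O(M\rho\eps^{-2}\log N)$ oracle calls suffice either to satisfy all constraints up to an additive $O(\eps)$ or to report correctly that they are infeasible.

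Let $G_j$ consist of $G[R_j]$ and the subtree of $T$ below $X_j$. Give the tree edge above $Y$ the capacity $\frac2qu(\partial Y)$, and replace every edge by two opposite arcs of the same capacity. Let $\calX_j$ be the set of triples $(g_j^s,g_j^t,(\beta_{ij})_{i\in I_j})$ with the following properties:
\begin{itemize}
\item $g^s_j$ and $g^t_j$ are nonnegative flows in $G_j$ with source $X_j$, and each respects the arc capacities;
\item for each $i\in I_j$, the flow $g_j^s$ delivers $\beta_{ij}$ to $s_i$, and $g_j^t$ delivers $\beta_{ij}$ to $t_i$;
\item $0\le\beta_{ij}\le d_i$ for C-MCF, and $0\le\beta_{ij}\le u(E)$ for M-MCF.
\end{itemize}
A block is the product of the sets $\calX_j$ over one of the $M$ groups. There is one packing constraint for each edge of $G^+$: the total flow on its arcs, over all regions, is at most its capacity. The covering constraints are those of the target. All constraints are scaled to have right-hand side $1$.

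If the target is achievable, this system is feasible. Indeed, apply Theorem~\ref{thm:hub}(a), with $\beta=d$ in the case of C-MCF, and use~\eqref{eq:split} to divide each $g_j$ into two parts. Conversely, an $O(\eps)$-approximate solution gives, with $g_j=g_j^s+g_j^t$, a hub flow of the kind that a test must return.

\myparagraph{The width}
An edge of $G^+$ belongs to at most $D$ of the graphs $G_j$ in a group. For the tree edge above $Y$ this is because it belongs to $G_j$ only if $Y\subseteq X_j\subseteq R_j$. So a block contributes at most $4D$ to a packing constraint. It contributes at most $D$ to a demand constraint. A point of a block is itself a hub flow of load $(4D,8D/q)$. By Theorem~\ref{thm:hub}(b) its reward is at most $8D\cdot\OPT$, which is at most $16DF$ because $F\ge\OPT/2$. We can therefore take $\rho=O(D)$.

\myparagraph{The oracle}
Take two copies of $G_j$ and identify their nodes $X_j$. For each $i\in I_j$, add an arc from $t_i$ in the second copy to $s_i$ in the first, with capacity equal to the upper bound on $\beta_{ij}$. Circulations in this graph correspond exactly to the points of $\calX_j$. The first copy carries the reverse of $g_j^s$, the second carries $g_j^t$, and the added arcs carry the amounts $\beta_{ij}$.

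Minimizing a linear function over a block is thus one minimum-cost circulation problem on the disjoint union of these graphs, which has $O(D(m+k))$ arcs. To make the data integral, round the target down to an inverse-polynomial grid before the test, and round the costs to such a grid in each call. The first rounding changes the target by a factor $1-O(\eps)$. All variables are polynomially bounded, so the second causes an error of at most $\eps/M$ if the grid is fine enough.

A test makes $O(MD\eps^{-2}\log n)=\Ot(h^2\eps^{-4})$ calls, and it spends $\Ot(m+k)$ further time per call. This proves Theorem~\ref{thm:mincost}. \qed

\subsection{Recovering the flows: proof of Theorem~\ref{thm:flows}}

Both tests return flows $g_j$ of total support size $\Ot(\kappa m)$. They can be made acyclic in time nearly linear in this size~\cite{SleatorTarjan1983}. After that, any linear combination of the unit flows $g_{j,v}$ of Section~\ref{sec:back} is computed by one pass over $g_j$ in reverse topological order. So the vectors $\hat f_i$ and $r_i$ in~\eqref{eq:residual} can be computed in time $\Ot(\kappa m)$ for a given $i$. Any linear combination of them over all $i$ takes time $\Ot(\kappa(m+k))$.

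It remains to route the residuals $r_i$. Theorem~\ref{thm:tree} says only that this is possible. We obtain an explicit routing by applying our own algorithm to one fixed instance.

\begin{lemma}\label{lem:oblivious}
Using one test with $\Ot(n)$ commodities and polylogarithmic $q$, one can construct a linear map $\calR$ with the following properties. The flow $\calR b$ routes $b$ and can be computed in time $\Ot(mh^2)$. Every family $(\calR b_i)$ has congestion at most $\alpha'\|(b_i)\|$, where $\alpha'=\log^{O(1)}n$.
\end{lemma}

\begin{proof}
Extend $\calC$ to a laminar family $\calD$ whose inclusion tree is binary, by placing a balanced binary tree over the children of each cluster. Each vertex lies in at most $D'=O(D\log n)$ members of $\calD$. Write $Z^\uparrow$ for the parent of $Z\in\calD\setminus\{V\}$.

For a non-singleton $Z\in\calD$ and $v\in Z$, let $\mu_Z(v)$ be the total capacity of the edges at $v$ that leave the child of $Z$ containing $v$. Set $\mu_Z=0$ outside $Z$. The total mass $\mu_Z(V)$ is at least $u(\partial Z)$, and it is at least $u(\partial Z')$ for each child $Z'$ of $Z$. Moreover,
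\begin{equation}\label{eq:mu}
 \mu_Z(Y)\le u(\partial Y)\qquad\text{for all }Y\in\calD\text{ with }Y\subsetneq Z,
\end{equation}
since such a $Y$ lies inside one child of $Z$. Put $\nu_Z=\mu_Z/\mu_Z(V)$, put $\nu_{\{v\}}=\one_v$, and define
\[
 a_Z=u(\partial Z)\,(\nu_Z-\nu_{Z^\uparrow})\qquad\text{for }Z\in\calD\setminus\{V\}.
\]
Telescoping along leaf-to-root paths shows that every demand vector satisfies
\begin{equation}\label{eq:basis}
 b=\sum_{Z\ne V}\frac{b(Z)}{u(\partial Z)}\,a_Z .
\end{equation}

Write each $a_Z$ as a sum of at most $|Z^\uparrow|$ demands between pairs, by greedily matching its positive entries with its negative ones. This gives $O(nD')$ pairs in all, and their demands lie between $n^{-O(1)}$ and $n^{O(1)}$. A cluster $Y\in\calC$ separates a pair of $a_Z$ only if $Y\subsetneq Z^\uparrow$, which holds for at most $2D'$ sets $Z$. For such a $Z$, the separated demand is at most
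\[
 u(\partial Z)\,\nu_Z(Y)+u(\partial Z)\,\nu_{Z^\uparrow}(Y)\le2u(\partial Y).
\]
Here the second term is bounded by~\eqref{eq:mu}. The first is $0$ if $Y\cap Z=\varnothing$, equals $u(\partial Y)$ if $Y=Z$, and is bounded by~\eqref{eq:mu} if $Y\subsetneq Z$. By Theorem~\ref{thm:tree}, all the pairs can be routed together with congestion $\sigma:=4D'\alpha$.

Run a C-MCF test on these pairs with their demands divided by $\sigma$. Use a small constant $\eps$ and a $q_0$-cover, where $q_0$ is chosen below. The target is achievable, so the test succeeds. Rescale the vectors $\hat f_i,r_i$ of each pair by a factor $O(\sigma)$ so that the pair gets exactly its original demand, and sum over the pairs of $a_Z$. By~\eqref{eq:residual} we get flows $\phi_Z$ and demand vectors $\psi_Z$ such that
\[
 \phi_Z\text{ routes }a_Z-\psi_Z,\qquad
 (\phi_Z)\text{ has congestion }O(\sigma),\qquad
 \|(\psi_Z)\|=O(\sigma/q_0).
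\]

Define linear maps $\Phi$ and $\Psi$ by replacing $a_Z$ on the right of~\eqref{eq:basis} with $\phi_Z$ and with $\psi_Z$, respectively. Then $\Phi b$ routes $b-\Psi b$. Any family $(b_i)$ can be routed with congestion $\alpha\|(b_i)\|$, so $\sum_i|b_i(Z)|\le\alpha\|(b_i)\|\,u(\partial Z)$ for every vertex set $Z$. It follows that $(\Phi b_i)$ has congestion $O(\alpha\sigma)\|(b_i)\|$, and that
\[
 \|(\Psi b_i)\|\le O(\alpha\sigma/q_0)\,\|(b_i)\|\le\tfrac12\|(b_i)\|
\]
if $q_0$ is a large enough constant multiple of $\alpha\sigma$.

Let $\tau=\lceil\log_2(2u(E))\rceil$. Define $\calR b$ as $\sum_{\ell<\tau}\Phi\Psi^\ell b$ plus the routing of $\Psi^\tau b$ along a fixed spanning tree of $G$. This flow routes $b$. For a family $(b_i)$, the sum over $\ell$ has congestion $O(\alpha\sigma)\|(b_i)\|$. Since singletons are clusters, the spanning tree carries at most
\[
 \sum_i\sum_v|(\Psi^\tau b_i)(v)|\le2u(E)\,2^{-\tau}\|(b_i)\|\le\|(b_i)\|
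\]
on each edge, and capacities are at least $1$. Thus $\alpha'=O(\alpha\sigma)$. Each application of $\Phi$ or $\Psi$ is a linear combination of the kind discussed before the lemma, and it takes time $\Ot(mh^2)$.
\end{proof}

To finish, run the main algorithm with $\max\{\alpha,\alpha'\}$ in place of $\alpha$, which affects only logarithmic factors. Let $(\lambda,\delta)$ be the load of the final hub flow and $\beta$ its value. By~\eqref{eq:residual} and Lemma~\ref{lem:oblivious}, the flows
\[
 f_i=\frac{\hat f_i+\calR r_i}{\lambda+\alpha'\delta}
\]
are $s_i$-$t_i$ flows of congestion at most $1$ and of values $(1-O(\eps))\beta_i$. We return these values. Each $f_i$ can be computed in time $\Ot(mh^2\eps^{-2})$. This proves Theorem~\ref{thm:flows}. \qed

\begin{remark}
The clusters, the cover and the map $\calR$ depend only on $G$, its capacities and $\eps$. They can be computed once and used for any set of commodities. The proofs do not extend to directed graphs as they stand, because Theorem~\ref{thm:tree} has no analogue there.
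\end{remark}

\end{document}
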